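\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryC}{Corollary of theorem C}
\newtheorem*{question}{Question}
\newcommand{\T}{\mathrm{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\tf}{\widetilde f}
\newcommand{\tg}{\widetilde g}

\begin{document}

\begin{center}
{\LARGE \bf Non-polygonal rotation sets in generic and in real-analytic families of torus diffeomorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 0.4truecm

\begin{abstract}
We study rotation sets of diffeomorphisms of the two-torus isotopic to the identity, and show that sets with infinitely many extreme points cannot be avoided in one-parameter families. Our first main result is that they appear in every generic family of diffeomorphisms near a homoclinic bifurcation of a Cherry flow. The second gives an open set of area-preserving families with the same property. In particular, arbitrarily close to any translation there are real-analytic area-preserving diffeomorphisms whose rotation sets are not polygons. In all these cases the extreme points accumulate on a rational vector, and we find the shape of the boundary near it. It lies between two parabolas in the area-preserving case, while in the dissipative case it determines the ratio of the Lyapunov exponents of a saddle. The proofs use a one-sided version of the mesh of stable and unstable manifolds.
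\end{abstract}

\section{Introduction}

The rotation set is a basic invariant of a homeomorphism $f$ of $\T^2=\R^2/\Z^2$ isotopic to the identity. Given a lift $\tf$ to the plane, Misiurewicz and Ziemian \cite{MZ} define $\rho(\tf)$ as the set of limits of sequences
$$
\frac{\tf^{n_k}(z_k)-z_k}{n_k},\qquad z_k\in\R^2,\quad n_k\to\infty,
$$
and prove that it is compact and convex. Every convex polygon with rational vertices is the rotation set of a smooth diffeomorphism \cite{Kw1}, and for a $C^0$-open and dense set of homeomorphisms the rotation set is such a polygon, possibly degenerate \cite{Pas}.

The first rotation set with infinitely many extreme points was found by Kwapisz \cite{Kw2}. His map is built from Denjoy examples and is of class $C^1$, and he asked about smoother examples. Boyland, de Carvalho and Hall \cite{BCH} described all the rotation sets in a particular family of homeomorphisms, obtained from maps of the figure eight, and found that uncountably many of them are not polygons. They also put forward the general problem of understanding how rotation sets bifurcate in families, and which shapes are typical.

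These constructions leave two questions open. Can the rotation set fail to be a polygon for a \emph{real-analytic} diffeomorphism? And does this happen in \emph{generic} families of diffeomorphisms, or can it always be removed by perturbing the family? The aim of this paper is to show that non-polygonal rotation sets occur in both settings, and that one parameter is enough.

Let us say that a $C^2$ vector field on $\T^2$ has a \emph{rotational loop} if it crosses some horizontal circle transversely and downwards, and the orbits which never meet this circle are exactly the following: a hyperbolic saddle $p$ with negative divergence, a homoclinic orbit of $p$ which goes once around the torus to the right, a source, and an orbit from the source to $p$. This is the usual picture of a Cherry flow at the moment when its only closed orbit turns into a homoclinic loop. A continuous family $(X_a)$ of $C^2$ vector fields \emph{unfolds} the loop of $X_0$ if the two branches forming the loop split in opposite directions for $a<0$ and for $a>0$. A diffeomorphism has a \emph{saddle connection} if an unstable branch of a saddle is contained in the stable manifold of a saddle.

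\begin{theoremA}
Suppose that $(X_a)$ unfolds a rotational loop, and let $a_0>0$ be small. If $(f_a)_{|a|\le a_0}$ is any continuous family of $C^2$ diffeomorphisms sufficiently $C^2$-close to the family of time-one maps of $(X_a)$, then for some $a$ either $f_a$ has a saddle connection, or the rotation set of $f_a$ has infinitely many extreme points.
\end{theoremA}

Generic one-parameter families of smooth diffeomorphisms have no saddle connections \cite{NPT}, so for them the second alternative holds. Families of torus maps close to flows are the setting in which Baesens, Guckenheimer, Kim and MacKay \cite{BGKM} studied three coupled oscillators and found rotation sets with interior near homoclinic bifurcations.

Our second result concerns area-preserving maps, and needs no genericity.

\begin{theoremB}
There is a nonempty $C^2$-open set of continuous one-parameter families of area-preserving diffeomorphisms of $\T^2$, isotopic to the identity, each of which contains a map whose rotation set has infinitely many extreme points. Moreover, every $C^\infty$-neighborhood of every translation contains a real-analytic area-preserving diffeomorphism whose rotation set has infinitely many extreme points.
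\end{theoremB}

Near the identity, the analytic examples are time-one maps of divergence-free equations $\dot z=Y(z,t)$, where $Y$ is a trigonometric polynomial in $z$ and $t$.

In \cite{Kw2} and \cite{BCH} the extreme points accumulate on irrational vectors. Here they accumulate on the rotation vector of a fixed saddle, and the boundary can be described near this vector. Whenever it makes sense, write
$$
r(t)=\max\{x:(x,-t)\in\rho(\tg)\}.
$$

\begin{theoremC}
The map $g$ given by the second alternative of theorem A, or by the first assertion of theorem B, can be chosen so that the following holds. Some lift $\tg$ fixes a saddle with eigenvalues $0<\mu<1<\lambda$, where $\kappa=-\log\mu/\log\lambda\ge1$. The set $\rho(\tg)$ has nonempty interior and is contained in $\{y\le0\}$, $r(0)=0$, and as $t\to0^+$,
\begin{equation}\label{shape}
\begin{cases}
C^{-1}\sqrt t\le r(t)\le C\sqrt t \quad\text{for some } C>1, & \text{if }\kappa=1,\\[4pt]
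r(t)=\dfrac{t\log(1/t)}{\log\kappa}+O(t), & \text{if }\kappa>1.
\end{cases}
\end{equation}
\end{theoremC}

Thus the rotation set determines $\kappa$, which is a modulus of the kind discovered by Palis \cite{Pal}.

\begin{corollaryC}
There are uncountably many non-polygonal rotation sets of real-analytic diffeomorphisms of $\T^2$, no two of which are related by an invertible integer affine map.
\end{corollaryC}

Let us explain the mechanism and where it comes from. A saddle has a \emph{full mesh} when every lift of one of its unstable branches crosses every lift of one of its stable branches \cite{AZ1,AK}. The idea we take from Addas-Zanata and Koropecki \cite{AK} is that compact stable and unstable arcs form barriers in the universal covering, that an unbounded branch has to cross them, and that the crossing then spreads by the $\lambda$-lemma. They use it to extend Pixton's theorem \cite{Pix}: for a generic map with a full mesh, accumulation of branches implies crossing.

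We apply this idea at a parameter where accumulation without crossing does occur. There, a lifted saddle $p$ is such that $W^u(p)$ touches $W^s(p+(1,0))$ from one side. A branch arriving from above is caught by the resulting horizontal barrier, and is handed on from each saddle of the barrier to the next. Consequently $W^u(p)$ crosses $W^s(p+(k,-1))$ for all large $k$, and the rotation set contains vectors in all these directions. But each step to the right takes longer than the previous one, so it contains no positive multiple of $(1,0)$. No polygon has both properties.

The growth of consecutive passage times near a homoclinic tangency goes back to Gavrilov and Shilnikov \cite{GaS}, and the quantity which governs it in the area-preserving case is a version of the invariant of Gonchenko and Shilnikov \cite{GoS}. That crossings produce rotation vectors is well known, and tangencies related to the growth of rotation sets were obtained in \cite{AZ2}. We prove the quantitative statements that we need. They describe the rotation set near one point only, and we do not know the answer to the following.

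\begin{question}
Can the rotation set of a real-analytic diffeomorphism of $\T^2$ have uncountably many extreme points?
\end{question}

Section 2 contains the definitions and the local estimates. In Section 3 we build the one-sided mesh and obtain rotation vectors from it. Section 4 proves the main technical result, Section 5 verifies its hypotheses for two kinds of maps, and Section 6 contains the proofs of theorems A, B and C.

\section{Preliminaries and additional results}

\subsection{Notation and some definitions}

We denote by $\diff^2_0(\T^2)$ the space of $C^2$ diffeomorphisms isotopic to the identity, with the $C^2$ topology. When $g$ is close to $f$, its lift $\tg$ is taken close to $\tf$. Points of the plane are written $(x,y)$, and $e=(1,0)$. Saddles and invariant manifolds are those of the lift. The letters $c$ and $C$ stand for positive constants which may change from line to line. They may depend on the map, but not on the orbit or on the number of iterates.

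\subsection{Passing near a saddle}

Let $p$ be a fixed point of $\tf$ with eigenvalues $0<\mu<1<\lambda$. After straightening the local invariant manifolds we have $C^2$ coordinates $(u,s)$ near $p$ in which
$$
\tf(u,s)=\big(u\,\hat\lambda(u,s),\ s\,\hat\mu(u,s)\big),
$$
where $\hat\lambda,\hat\mu$ are $C^1$ functions with values $\lambda,\mu$ at $p$. A \emph{box} at $p$ is a square $B=\{|u|,|s|\le\delta\}$, disjoint from its integer translates, such that the chart contains $B\cup\tf(B)\cup\tf^{-1}(B)$ and $\hat\lambda>1>\hat\mu>0$ on $B\cup\tf^{-1}(B)$. Inside the box the signs of $u$ and $s$ are preserved. We write
$$
Q=B\cap\{u>0,\ s>0\},\qquad h=us,\qquad \kappa=-\log\mu/\log\lambda .
$$

Local invariant manifolds depend continuously on the map in the $C^2$ topology \cite{PdM}. So every $g$ near $f$ has a box of the same size, whose chart is $C^2$-close and whose functions $\hat\lambda,\hat\mu$ are $C^1$-close to those of $f$. We use the same letters for the objects attached to $g$.

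\begin{lemma}\label{saddle}
There is $D>1$ such that, for $g$ near $f$, if the points $(u_i,s_i)=\tg^i(u_0,s_0)$ lie in $B$ for $0\le i<n$, then
$$
D^{-1}\lambda^n|u_0|\le|u_n|\le D\lambda^n|u_0|,\qquad D^{-1}\mu^n|s_0|\le|s_n|\le D\mu^n|s_0| .
$$
If $\hat\lambda\hat\mu\equiv1$ for $f$, then given $\epsilon>0$ we also have $|u_ns_n|\le(1+\epsilon)(\lambda\mu)^n|u_0s_0|$ for all $g$ close enough to $f$.
\end{lemma}

{\it Proof:} In $B$, $|u|$ grows and $|s|$ decays at a geometric rate, so $\sum_{i<n}(|u_i|+|s_i|)$ is uniformly bounded. The functions $\log(\hat\lambda/\lambda)$ and $\log(\hat\mu/\mu)$ are Lipschitz and vanish at $p$, so their sums along the orbit are uniformly bounded as well. For the last assertion, note that the Lipschitz constant of $\log(\hat\lambda\hat\mu)$ tends to zero as $g\to f$. $\Box$

\subsection{Gates}

We say that $f\in\diff_0^2(\T^2)$ \emph{has a gate} if some lift $\tf$ has a saddle $p$, with a box $B$, satisfying the following conditions.

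\begin{enumerate}
\item[(G1)] A horizontal line $\{y=y_0\}$ is mapped by $\tf$ strictly below itself, and $p$ belongs to the strip $A=\{y_0-1\le y\le y_0\}$.

\item[(G2)] The set $K$ of points whose whole orbit lies in $A$ equals $\bigcup_{i\in\Z}(E+ie)$, where $E$ is compact and $\tf$-invariant, $E\cap(E+e)=\{p+e\}$, and $E\cap(E+ie)=\emptyset$ for $|i|\ge2$. Among these translates only $E$ and $E-e$ meet $B$, and
$$
E\cap B\subset\{u\ge0\ge s\},\qquad (E-e)\cap B\subset\{s\ge0\ge u\}.
$$

\item[(G3)] There are a rectangle $G=I\times[-\eta,\eta]\subset\inter B\cap\{u>0\}$ and $m\ge1$ such that $R=\tf^m(G)-e$ is contained in $\inter B\cap\{s>0\}$. The interiors of $G$ and $R$ contain closed fundamental domains of the positive $u$-axis and of the positive $s$-axis, respectively. Writing $\tf^m-e=(U,S)$ on $G$, we have $\partial_sU>0$, and the function $M(u)=U(u,0)$ has maximum $0$ on $I$.

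\item[(G4)] Either $\lambda\mu<1$, or else $\hat\lambda\hat\mu\equiv1$ and $S\,\partial_sU<u$ at every point $(u,0)$ with $M(u)=0$.
\end{enumerate}

The case $M\equiv0$ is allowed. For $g$ near $f$ we define $G,R,U,S,M$ in the same way, keeping $I,\eta$ and $m$. Then (G1) and (G3) still hold for $g$, except for the value of
$$
\Delta(g)=\max_IM,
$$
which depends continuously on $g$. We call $g$ \emph{grazing} if
$$
\Delta(g)=0,\qquad M\not\equiv0,\qquad \lambda\mu\le1 .
$$

If an orbit visits $G$ several times during one stay in $B$, then these visits are consecutive and $U$ has the same sign at all of them, because $\tg$ preserves the sign of $u$ in $B$. In particular, for a grazing map there are points $u_*,u_-$ in the \emph{interior} of $I$ such that
\begin{equation}\label{twopoints}
M(u_*)=0,\qquad M(u_-)<0 .
\end{equation}

The next lemma says that an orbit which gets through the gate comes out closer to the invariant manifolds than it went in.

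\begin{lemma}\label{contract}
Suppose $f$ has a gate. There are $\epsilon_0>0$ and $\theta<1$ such that the following holds for every grazing $g$ near $f$. Let $z\in G$ satisfy $U(z)>0$. Then $s(z)>0$. If moreover $h(z)\le\epsilon_0$, then the forward orbit of $w=\tg^m(z)-e$ visits $\inter G$ before it leaves $Q$, and every visit $z'=\tg^n(w)$ to $G$ during this stay satisfies
$$
h(z')\le\theta\,h(z),\qquad h(z')\le C\,h(z)^\kappa,\qquad n\ge\frac{\log(1/h(z))}{\log\lambda}-C .
$$
\end{lemma}

{\it Proof:} Write $z=(u,s)$. For some $s^*$ between $0$ and $s$,
\begin{equation}\label{mvt}
0<U(z)=M(u)+s\,\partial_sU(u,s^*)\le s\,\partial_sU(u,s^*).
\end{equation}
Hence $s>0$ and $U(z)\le Ch(z)$. In this proof the constants are uniform for $g$ near $f$. By lemma \ref{saddle}, the first coordinate of the orbit of $w$ needs at least $\log(1/h(z))/\log\lambda-C$ iterates to reach $I$, and from then on the second coordinate is at most $Ch(z)^\kappa$. If $\epsilon_0$ is small, the orbit is then so close to the $u$-axis that it cannot jump over $\inter G$. This proves everything except the first inequality.

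If $\lambda\mu<1$ for $f$, then $h(z')\le D^2(\lambda\mu)^nU(z)S(z)\le C(\lambda\mu)^nh(z)$, and $n$ is as large as we wish when $\epsilon_0$ is small.

In the other case of (G4), inequality (\ref{mvt}) gives $M(u)>-C\epsilon_0$. So if $\epsilon_0$ is small and $g$ is close to $f$, both $z$ and $(u,s^*)$ are close to a zero of the function $M$ of $f$. Then (G4) and (\ref{mvt}) give $h(w)=U(z)S(z)\le\theta_0h(z)$ for a fixed $\theta_0<1$. As $\lambda\mu\le1$, the last part of lemma \ref{saddle} concludes the proof, with any $\theta\in(\theta_0,1)$. $\Box$

\section{A one-sided mesh}

Throughout this section $g$ is a grazing map close to a map with a gate. A \emph{half-crossing of size $\epsilon$} is an arc in $R$ on which $u$ takes all values in $[0,\epsilon]$. A \emph{crossing of size $\epsilon$} is an arc in $R$ on which $u$ takes all values in $[-\epsilon,\epsilon]$.

\begin{lemma}\label{arcs}
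Let $\alpha$ be a half-crossing of size $\epsilon$, and let $\lambda^n\epsilon>D\delta$.
\begin{enumerate}
\item For every compact interval $J\subset(0,\delta)$, the set $\tg^n(\alpha)$ contains an arc in $J\times[c\mu^n,C\mu^n]$ joining the two vertical sides of this rectangle. If $\alpha$ is a crossing, the same holds for $J\subset(-\delta,0)$.
\item If also $n\ge n_0$, where $n_0$ depends only on $g$, then $\tg^n(\alpha)$ contains an arc in $\inter G$ with $U\ge c\mu^n$ at one endpoint and $U\le-c\mu^n$ at the other. Thus $\tg^{n+m}(\alpha)-e$ contains a crossing of size $c\mu^n$.
\end{enumerate}
\end{lemma}

{\it Proof:} Passing to a subarc, assume that $\alpha$ goes from $\{u=0\}$ to $\{u=\epsilon\}$ inside $\{u\ge0\}$. Consider the points of $\alpha$ whose first $n$ iterates stay in $B$ and whose $n$-th iterate has $u<\max J$. For such a point all these iterates lie in $\inter B$, so the condition is open. It holds at the initial point of $\alpha$, and by lemma \ref{saddle} it fails at the final one. At the first point where it fails, the iterates are still in $B$ and the last one has $u=\max J$. Since $s$ is bounded below by a positive constant on $R$, lemma \ref{saddle} gives the bounds on the second coordinate. The negative side is treated in the same way.

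For item 2, apply item 1 to the interval with endpoints $u_*$ and $u_-$ from (\ref{twopoints}). For large $n$ the resulting arc lies in $\inter G$. Over $u_*$ we have $U\ge c\mu^n$, because $M(u_*)=0$ and $\partial_sU>0$. Over $u_-$ we have $U\le M(u_-)/2\le-c\mu^n$. $\Box$

\vskip0.2truecm

So an unstable manifold which reaches the gate from the correct side crosses the stable manifolds of all the following saddles. We say that $g$ is \emph{fed from above} if, for some $j\in\Z$, the manifold $W^u(p+(j,1))$ contains an arc in $G$ on which $U$ takes the value $0$ and a positive value.

\begin{proposition}\label{lower}
If $g$ is fed from above, there is $j_0\in\Z$ such that for every $k\ge1$
$$
\frac{(k+j_0,-1)}{T_k}\in\rho(\tg),
$$
where $T_k$ is a positive integer with $T_k\le Ck^2$ if $\kappa=1$, and $T_k\le C\kappa^k$ if $\kappa>1$.
\end{proposition}

{\it Proof:} The image of the given arc under $\tg^m-e$ is a half-crossing. By item 2 of lemma \ref{arcs}, after an integer translation we find a compact arc $\gamma\subset W^u(p)$ and a vector $d=(j_1,-1)$ such that $\gamma-d\subset\inter G$ and $U$ has opposite nonzero signs at the endpoints of $\gamma-d$.

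Choose $N$ with $\tg^{-N}(\gamma)=J\times\{0\}\subset\inter B$. As $p\notin\gamma$, the interval $J$ does not contain $0$. By continuity there are $\eta_1,\epsilon_1>0$ such that
\begin{quote}
$(*)$\quad every arc in $J\times[-\eta_1,\eta_1]$ which joins the two vertical sides is mapped by $\tg^{N+m}-d-e$ to a crossing of size $\epsilon_1$.
\end{quote}

Fix a large integer $n_1$, and put $n_{i+1}=\lceil\kappa n_i+C_1\rceil$ with $C_1>0$ large. Since $\mu=\lambda^{-\kappa}$, we can arrange that
$$
n_i\ge n_0,\qquad C\mu^{n_i}\le\eta_1,\qquad \lambda^{n_1}\epsilon_1>D\delta,\qquad \lambda^{n_{i+1}}c\mu^{n_i}>D\delta
$$
for all $i$, where $c,C,n_0$ are the constants of lemma \ref{arcs}.

Let $\alpha$ be any crossing of size $\epsilon_1$. Apply item 2 of lemma \ref{arcs} $k$ times, with $n=n_1,\dots,n_k$. Then apply item 1, with $n=n_{k+1}$ and the interval $J$, and finally $(*)$. We conclude that some subarc of $\alpha$ is mapped by $\tg^{T_k}-d_k$ onto a crossing of size $\epsilon_1$, where
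$$
T_k=n_1+\dots+n_{k+1}+(k+1)m+N,\qquad d_k=(k+1)e+d .
$$
Repeating this, we get a decreasing sequence of subarcs of $\alpha$. A point $z$ in their intersection satisfies $\tg^{lT_k}(z)\in R+ld_k$ for all $l\ge0$, so $d_k/T_k\in\rho(\tg)$. Finally, $n_i\le Ci$ if $\kappa=1$ and $n_i\le C\kappa^i$ if $\kappa>1$, which gives the bounds on $T_k$. $\Box$

\section{Main technical result}

\begin{theorem}\label{main}
Suppose $f$ has a gate, and let $g$ be a grazing map, fed from above and sufficiently $C^2$-close to $f$. Then:

A) $\rho(\tg)$ has nonempty interior and is contained in $\{y\le0\}$, $r(0)=0$, and (\ref{shape}) holds.

B) The origin is a limit of other extreme points of $\rho(\tg)$.
\end{theorem}

The main step is to show that no orbit moves to the right much faster than those found in proposition \ref{lower}. For $n\ge0$, let
$$
\psi(n)=C\sqrt n+C\quad\text{if }\kappa=1,\qquad\qquad \psi(n)=\frac{\log(1+n)}{\log\kappa}+C\quad\text{if }\kappa>1 .
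$$

\begin{proposition}\label{upper}
Suppose $f$ has a gate and $g$ is grazing and close to $f$. If the constant in $\psi$ is large enough, then every orbit segment $z_0,\dots,z_n$ of $\tg$ contained in $A$ satisfies $x(z_n)-x(z_0)\le\psi(n)$.
\end{proposition}

{\it Proof:} Let $V=\{|u|,|s|<\delta_1\}$ and $V^+=V\cap Q$. We choose $\delta_1$ so small that the closures of $\tg^{\pm1}(V)$ lie in $\inter B$, that $V\cap G=\emptyset$, and that
\begin{enumerate}
\item[(a)] the backward orbit of every point of $V^+$ stays in $Q$ until it meets $R$.
\end{enumerate}
This is possible because $\inter R$ contains a closed fundamental domain of the $s$-axis. Next we choose $\epsilon_2\in(0,\epsilon_0]$ such that
\begin{enumerate}
\item[(b)] the backward orbit of every point of $G$ with $0<h\le\epsilon_2$ stays in $Q$ until it meets $V^+$.
\end{enumerate}
Both choices are valid for all $g$ near $f$.

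Let $K$ and $E$ be the sets given by (G2) for $f$, and let $\mathcal N$ be the $\epsilon$-neighborhood of $K$. If $\epsilon$ is small and $g$ is close to $f$, the following hold.
\begin{enumerate}
\item[(c)] $h\le\epsilon_2$ on $\mathcal N\cap G$. Indeed, $h\le0$ on $K\cap B$ in the chart of $f$.
\item[(d)] Each point of $\mathcal N\setminus(V+\Z e)$ is $\epsilon$-close to exactly one set $E+ie$; we call $i$ its \emph{index}. If a point and its image both lie in $\mathcal N\setminus(V+\Z e)$, they have the same index. Indeed, $E$ is $\tf$-invariant, and away from the saddles its translates are at positive distance from each other.
\end{enumerate}
Since $A/\Z e$ is compact, there is $N$ such that, for $g$ near $f$, a point belongs to $\mathcal N$ whenever its iterates of order between $-N$ and $N$ lie in $A$. Discarding at most $N$ points at each end, we may assume that the segment lies in $\mathcal N$.

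\vskip0.2truecm

{\bf The index can only increase through a translate of $V^+$.} By (d), the index changes only during a stay in a translate of $V$, say in $V$ itself. Let $z$ be the point just before this stay and $z'$ the point just after it. They lie in $\tg^{-1}(V)$ and $\tg(V)$, so by (G2) their indices are $-1$ or $0$. Suppose that $z$ has index $-1$ and $z'$ has index $0$. As $z\notin V$ and $\tg(z)\in V$, we have $|s(z)|\ge\delta_1$. As $z$ is close to $(E-e)\cap B\subset\{s\ge0\}$, this gives $s(z)>0$ if $\epsilon$ was chosen small. In the same way $u(z')>0$. Signs are preserved in $B$, so the stay takes place in $V^+$.

The index differs from the coordinate $x$ by a bounded amount. Hence a segment in $\mathcal N$ which avoids $V^++\Z e$ moves at most $C$ to the right. It is therefore enough to treat a segment whose last point $z_n$ lies in $V^++\Z e$, and after a translation we assume $z_n\in V^+$.

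\vskip0.2truecm

{\bf The orbit before a visit to $V^+$.} By (a), the backward orbit of $z_n$ stays in $Q$ until it meets $R$. So $m$ iterates earlier it is at a point of $G-e$ where $U>0$, and hence $s>0$ by lemma \ref{contract}. (Here and below we use the translated coordinates in translates of $B$.) If this point belongs to the segment, then by (c) and (b) its backward orbit stays in $Q-e$ until it meets $V^+-e$. We repeat the argument until we reach the beginning of the segment.

Let $k$ be the number of points of the segment found in this way in $G-e,G-2e,\dots$. The part of the segment before the earliest of them consists of at most two stays in boxes and $m$ further iterates. Thus
$$
x(z_n)-x(z_0)\le k+C .
$$
List these $k$ points in chronological order, and let $L_l$ be the value of $\log(1/h)$ at the $l$-th one. By (c), lemma \ref{contract} applies to each consecutive pair. It gives
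$$
L_1\ge\log(1/\epsilon_0),\qquad L_{l+1}\ge L_l+\log(1/\theta),\qquad L_{l+1}\ge\kappa L_l-C,
$$
and the time between the $l$-th point and the next is at least $L_l/\log\lambda-C$.

In particular $L_l\ge cl-C$. Adding the times, we get $k\le C\sqrt n+C$, which settles the case $\kappa=1$. If $\kappa>1$, then $L_l-C/(\kappa-1)\ge1$ after a bounded number of steps, and from then on this difference is multiplied by at least $\kappa$ at each step. So $n\ge c\kappa^k-C$, that is, $k\le\log(1+n)/\log\kappa+C$. $\Box$

\vskip0.2truecm

{\bf Proof of A.} By (G1), every half-plane $\{y\le y_0+i\}$, $i\in\Z$, is forward invariant under $\tg$. So no orbit rises by more than $1$, and $\rho(\tg)\subset\{y\le0\}$.

Take any orbit segment $z_0,\dots,z_n$, and put $L=y(z_0)-y(z_n)+2$. The segment splits into $l\le L$ pieces, each contained in a vertical translate of $A$. We enlarge the constant in $\psi$ to account for the single steps between the pieces. The function $\psi$ is positive, increasing and concave, so $l\mapsto l\psi(n/l)$ is nondecreasing. Proposition \ref{upper} and Jensen's inequality give
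$$
x(z_n)-x(z_0)\le l\,\psi(n/l)\le L\,\psi(n/L).
$$
Now divide by $n$ and let $n\to\infty$. If $(x,-t)\in\rho(\tg)$, then $x\le t\psi(1/t)$ when $t>0$, and $x\le0$ when $t=0$. As $p$ is fixed, $0\in\rho(\tg)$. This gives $r(0)=0$ and the upper bounds in (\ref{shape}).

By proposition \ref{lower} and convexity, $t\,(k+j_0,-1)\in\rho(\tg)$ whenever $0\le t\le1/T_k$. Hence $\rho(\tg)$ has interior, and $r(t)\ge(k+j_0)t$ for such $t$. Given a small $t$, we can take $k\ge c/\sqrt t$ if $\kappa=1$, and $k\ge\log(1/t)/\log\kappa-C$ if $\kappa>1$. These are the lower bounds in (\ref{shape}).

\vskip0.2truecm

{\bf Proof of B.} The function $r$ is concave near $0$, and by part A we have $r(t)\to0$ and $r(t)/t\to\infty$ as $t\to0^+$. So $r$ is not affine on any interval $(0,t_1)$. Hence there are arbitrarily small $t>0$ for which $(r(t),-t)$ is an extreme point. $\Box$

\section{On maps which have a gate}

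\subsection{Flows with a rotational loop}

\begin{proposition}\label{flows}
The time-one map $f$ of a vector field with a rotational loop has a gate, and every grazing map close to $f$ is fed from above.
\end{proposition}

{\it Proof:} Let $\tf$ be the time-one map of the lifted field, and let $A$ be the strip between two consecutive lifts of the transverse circle. Then (G1) holds. The lifts of the loop form an invariant curve $\Gamma\subset A$ through the points $p+ie$. Orient the chart at $p$ so that the positive half-axes lie in $\Gamma$. Let $E$ be the closure of the union of two orbits: the one from $p$ to $p+e$, and the one from a source to $p$. Then (G2) holds for a small box.

The negative unstable branch of $p$ is not in $K$. It therefore leaves $A$ through the lower boundary, and so it lies below $\Gamma$. It follows that $Q$ is the only quadrant at $p$ which lies above $\Gamma$. Take an interval $I$ containing a closed fundamental domain in its interior, then $m$ large, and then $\eta$ small. We have $M\equiv0$, so $\partial_sU\neq0$. Its sign is positive because $\tf$ preserves the upper side of $\Gamma$. This proves (G3), and (G4) holds because the divergence at $p$ is negative.

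The negative unstable branch of $p+(0,1)$ enters $A$ from above and cannot cross $\Gamma$. Modulo $e$, its $\omega$-limit set is thus contained in $\Gamma$, and so contains $p$. The branch does not lie in the stable manifold of any $p+ie$, since these manifolds are contained in $K$. So it passes through translates of $Q$, and across translates of $G$, at arbitrarily small positive height.

Consequently there is $j$ such that, for every $g$ near $f$, the manifold $W^u(p+(j,1))$ contains an arc $\gamma\subset\inter G$ whose endpoints are a point and its image under $\tg$, and on which $0<h<\epsilon_0$ and $U>0$.

Let $g$ be grazing. By lemma \ref{contract}, the orbit of each $z\in\gamma$ has a first passage, through $Q+e$, during which it visits $\inter G+e$. If $U>0$ at this visit, it has a second passage, through $Q+2e$, and so on. At the visits to $G+ie$ during the $i$-th passage we have $0<h\le\theta^i\epsilon_0$. Denote by $\sigma_i(z)$ the sign of $U$ at these visits.

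Suppose that all points of $\gamma$ have an $i$-th passage, and let $\bar u\in\inter I$. We claim that one of these passages meets the segment $\{u=\bar u\}$. Let $\nu(z)$ be the first time, during the $i$-th passage of $z$, at which $u\ge\bar u$. If equality never occurred, $\nu$ would be locally constant on $\gamma$. But its values at the two endpoints of $\gamma$ differ by one. This proves the claim.

Taking $\bar u=u_*$ as in (\ref{twopoints}), we see that $\sigma_i$ is positive somewhere on $\gamma$. Taking $\bar u=u_-$, we see that it is negative somewhere if $i$ is large. So there is a first $i\ge1$ for which $\sigma_i$ is not positive everywhere. For this $i$, the sets $\{\sigma_i>0\}$ and $\{\sigma_i<0\}$ are open in $\gamma$, and the first one is nonempty and proper. At one of its boundary points $\sigma_i=0$. A small subarc around this point has an iterate in $G+ie$, on which $U$ takes the value $0$ and a positive value. Translating by $-ie$, we see that $g$ is fed from above. $\Box$

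\subsection{An area-preserving model}

\begin{proposition}\label{model}
Every $C^\infty$-neighborhood of the identity contains a smooth area-preserving map $f$ which has a gate and is grazing, and such that every $g$ near $f$ is fed from above. Moreover, the zeros of $M$ lie on a single orbit of $\tf$.
\end{proposition}

{\it Proof:} We compose the flow of a pendulum with a small downward drift which vanishes along one orbit of the separatrix.

\vskip0.2truecm

{\bf The construction.} Let $H(x,y)=\sin^2\pi y-\frac12\sin^2\pi x$, $A=\{|y|\le1/2\}$ and $p=(0,0)$. For $0\le h\le1/4$, the set $\{H=h\}\cap A$ is the union of two graphs over the $x$-axis, an upper one and a lower one. For $h=0$ they meet at the points $ie$ and bound a chain of closed disks, which we call the \emph{eyes}. By the \emph{separatrix} we mean the upper graph for $h=0$.

Let $\zeta$ be a smooth function with $\zeta(h)=h$ for $h\le1/8$, which is constant for $h\ge1/4$. Let $\varphi^t$ be the flow of $(\partial_y(\zeta\circ H),-\partial_x(\zeta\circ H))$. It preserves $H$, it has a saddle at $p$, and where $H\le1/8$ it satisfies $\dot x=\partial_yH=\pi\sin2\pi y$. Fix a small $\tau>0$ with $\pi\tau<1/6$, and put $J=[5/12,7/12]$. Apart from the saddles, every orbit of $\varphi^\tau$ in $\{0\le H\le1/8\}$ has a point with $x\in J+\Z$.

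Let $z_0$ be the point of the separatrix over $x=1/2$, and let $z_i=\varphi^{i\tau}(z_0)$, with first coordinate $x_i\in(0,1)$. Choose smooth $1$-periodic functions $w$ and $\beta$ such that, on $[0,1]$:
\begin{itemize}
\item $w\ge0$, $w$ has mean $1$, and $w>0$ exactly on $(1/3,2/3)\setminus\{x_i:i\in\Z\}$;
\item $\beta$ has compact support in $(1/3,2/3)$, and $\beta(x_i)=0$, $\beta'(x_i)>0$ for the finitely many $x_i$ in this interval.
\end{itemize}
For a small $h_0\in(0,1/16)$ and all $0<h\le2h_0$, the function $w+h\beta'$ is nonnegative, and it is positive on $J$ and on the support of $\beta$.

Let $W$ be a primitive of $w$. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ exactly on $(-\infty,h_0]$ and zero on $[2h_0,\infty)$. Define
$$
P(x,h)=\chi(h)\big(W(x)+h\beta(x)\big)+(1-\chi(h))\,x,\qquad F(x,y)=P(x,H(x,y)),
$$
and let $Z=(\partial_yF,-\partial_xF)$. Since $F-x$ is $\Z^2$-periodic, $Z$ is a divergence-free field on the torus with mean $(0,-1)$. It vanishes near $p$ and equals $(0,-1)$ where $H\ge2h_0$. A direct computation gives
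\begin{equation}\label{lyap}
dH(Z)=-\,\partial_xP(x,H)\ \partial_yH,\qquad \partial_xP=\chi\cdot(w+h\beta')+1-\chi .
\end{equation}
Note that $\partial_xP\ge0$ for $h\ge0$, and $\partial_xP>0$ for $h>h_0$. Also,
\begin{equation}\label{vanish}
H\ge0\ \text{ and }\ \partial_xP(x,H)=0\quad\Longrightarrow\quad Z=0,
\end{equation}
because at such a point $H\le h_0$ and $\partial_hP=\beta(x)=0$.

We set $\tf=Z^\epsilon\circ\varphi^\tau$, where $Z^t$ is the flow of $Z$ and $\epsilon>0$ is small. Taking first $\tau$ and then $\epsilon$ small, $f$ is as close to the identity as we wish.

\vskip0.2truecm

{\bf Conditions (G1) and (G2).} Near the line $\{y=1/2\}$, $\tf$ is the translation by $(0,-\epsilon)$, so (G1) holds. Let $A^\pm=A\cap\{H>0,\ \pm y>0\}$. By (\ref{lyap}), a backward orbit starting in $A^+$ remains in $A^+$ as long as it stays in $A$, and $H$ does not decrease along it.

Suppose that $K$ meets $A^+$. Taking an $\alpha$-limit set modulo $e$, we obtain a whole orbit in $A^+$ along which $H$ is constant. Then $dH(Z)=0$ along the trajectories of $Z$ followed by this orbit. These trajectories are not contained in $\{y=1/2\}$, so by (\ref{lyap}) and (\ref{vanish}) we have $H\le h_0$, $\partial_xP=0$ and $Z=0$ along them. We have found an orbit of $\varphi^\tau$ in $\{0<H\le h_0\}$ which avoids $\{x\in J+\Z\}$, and this is impossible. The same argument with forward orbits shows that $K\cap A^-=\emptyset$.

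So $K$ lies in the union of the eyes. The map $\varphi^\tau$ preserves each eye, while $Z^\epsilon$ is close to the identity and equal to it near the points where eyes meet. Hence $E=K\cap\{0\le x\le1\}$ is invariant. By the Morse lemma there are smooth coordinates near $p$ in which $H=us$, with the positive half-axes on the separatrix and the $u$-axis unstable. The eyes to the right and to the left of $p$ are then $\{u\ge0\ge s\}$ and $\{s\ge0\ge u\}$. This gives (G2) for a small box, independent of $\epsilon$. We take the whole chart inside the region where $Z=0$, so that $\hat\lambda\hat\mu\equiv1$.

\vskip0.2truecm

{\bf Conditions (G3) and (G4).} For $\epsilon=0$, condition (G3) holds with $M\equiv0$, as in proposition \ref{flows}. For small $\epsilon$ we only need to determine the sign of $M$. On the separatrix $dH(Z)=-w\,\partial_yH\le0$, so the regions below it, open and closed, are forward invariant under both flows. Therefore $M\le0$, and $M(u)=0$ only if the orbit of $(u,0)$ stays on the separatrix, together with the intervening trajectories of $Z$. By (\ref{vanish}), this happens exactly when it is an orbit of $\varphi^\tau$ along which $w=0$. Since this orbit has a point over $J$, it must be $(z_i)$. Thus $\Delta(f)=0$ and $M\not\equiv0$.

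The field $Z$ vanishes at each $z_i$, and $w(x_i)=w'(x_i)=0$. So, by (\ref{lyap}), the derivative of $Z^\epsilon$ at $z_i$ multiplies $dH$ by
$$
\exp\big(-\epsilon\,\beta'(x_i)\,\partial_yH(z_i)\big).
$$
This factor is at most $1$, and it is smaller than $1$ for $i=0$. Hence at a zero $(u,0)$ of $M$ we have $d(US)=\theta_0\,d(us)$ with $0<\theta_0<1$. As $U=0$ there, $S\,\partial_sU=\theta_0u<u$. So $f$ has a gate and is grazing.

\vskip0.2truecm

{\bf Nearby maps are fed from above.} For small $\epsilon$, the arc of $W^u(p)$ from $p$ to $z_0$ and the arc of $W^s(p+e)$ from $z_0$ to $p+e$ are $C^1$-close to arcs of the separatrix. Together with their translates by $\Z e$, they form the graph $\Gamma\subset A$ of a periodic function. Let $\Gamma'=\Gamma+(0,1)$.

The mean displacement of $\tf$ with respect to area is $(0,-\epsilon)$. By Birkhoff's ergodic theorem there is a point $z$ with $y(\tf^n(z))\to-\infty$, and after an integer translation we may take $z$ above $\Gamma'$. Choose $n>0$ with $y(\tf^n(z))<-1$. The point $\tf^n(z)$ lies in the upper component of the complement of $\tf^n(\Gamma')$, so the vertical ray going down from it meets $\tf^n(\Gamma')$. The stable arcs of $\Gamma'$ are mapped into themselves. Hence some $W^u(p+(j,1))$ contains a point below $\Gamma$.

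Follow this manifold from its saddle to the first point where it meets $\Gamma$. Unstable manifolds of different saddles are disjoint, so this point is interior to a stable arc of $\Gamma$, and it is reached from above. As $\tf$ preserves orientation, the upper side of the stable arcs corresponds to $\{u>0\}$ in the box. After iterating and translating by a multiple of $e$, we obtain a half-crossing in some $W^u(p+(j',1))$. By item 2 of lemma \ref{arcs}, this manifold contains an arc in $\inter G$ at whose endpoints $U$ has opposite nonzero signs. Such an arc persists for all $g$ near $f$. $\Box$

\section{Proofs of the main results}

\subsection{Proof of theorem A}

Let $f$ be the time-one map of $X_0$, and let $\mathcal V$ be an open neighborhood of $f$ in which theorem \ref{main} and proposition \ref{flows} apply, and in which $\lambda\mu<1$. For small $a_0$, the time-one maps of $X_a$ with $|a|\le a_0$ lie in $\mathcal V$. Since the family unfolds the loop, $\Delta$ has opposite nonzero signs at $a=-a_0$ and $a=a_0$. Both properties hold for any nearby family $(f_a)$, so $\Delta(f_a)=0$ for some $a$.

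If $M\equiv0$ at this parameter, then a fundamental domain of an unstable branch of $p$ lies in $W^s(p+e)$, and $f_a$ has a saddle connection. Otherwise $f_a$ is grazing. It is then fed from above by proposition \ref{flows}, and theorem \ref{main} applies. $\Box$

\subsection{Proof of theorem B}

Let $f$ be given by proposition \ref{model}. Let $\mathcal V$ be an open neighborhood of $f$ in which theorem \ref{main} applies, $M\not\equiv0$, and every map is fed from above. Take a Hamiltonian flow $\Psi^a$ supported in a small disk around $z_0$, whose velocity at $z_0$ has $dH>0$. The disk is chosen to avoid the chart at the saddle and the other points $z_i$. Put $f_a=\Psi^a\circ f$.

Along the orbit $(z_i)$, the derivative of $\tf$ multiplies $dH$ by positive factors. Hence $\partial_aM>0$, for $a=0$, at each zero of $M$. Away from these zeros $M$ is negative, so $\Delta(f_a)$ has the sign of $a$ for small $a\ne0$. Fix such an $a_0>0$ with $f_a\in\mathcal V$ for $|a|\le a_0$. Every continuous family of area-preserving maps which is $C^2$-close to $(f_a)_{|a|\le a_0}$ contains a map with $\Delta=0$. This map has $\lambda\mu=1$, so it is grazing, and theorem \ref{main} proves the first assertion.

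By running the three flows which make up $f_a$ one after the other, we write $f_a$ as the time-one map of a smooth divergence-free field $Y_a(z,t)$, which is $1$-periodic in $t$ and affine in $a$. The Fej\'er means of $Y_a$ in $(z,t)$ are divergence-free trigonometric polynomials, and they converge to $Y_a$ in the $C^\infty$ topology, uniformly in $a$. Their time-one maps form families of real-analytic area-preserving diffeomorphisms to which the first assertion applies. Since $f$ can be taken arbitrarily close to the identity and $a_0$ arbitrarily small, we get analytic examples $g$ in every $C^\infty$-neighborhood of the identity.

Finally, let $v\in\frac1q\Z^2$. The map $z\mapsto\frac1q\tg(qz)$ commutes with the translation by $v$. So $z\mapsto\frac1q\tg(qz)+v$ lifts a real-analytic area-preserving diffeomorphism with rotation set $\frac1q\rho(\tg)+v$. For fixed $v$ it tends to the translation by $v$ as $g$ tends to the identity, and rational translations are dense. $\Box$

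\subsection{Proof of theorem C and of its corollary}

The maps found in theorem A and in the first assertion of theorem B satisfy the hypotheses of theorem \ref{main}, so theorem C is part A of that result.

For the corollary, let $(f_a)_{|a|\le a_0}$ and $\mathcal V$ be as in the proof of theorem B. Let $\xi$ be a bump function supported in the box with $\xi(p)=1$, and define
$$
\Theta_b(u,s)=\big(u,\ s\,(1-b\,\xi(u,s))\big),\qquad f_{a,b}=\Theta_b\circ f_a .
$$
For small $b_0>0$ and $b\in[b_0,2b_0]$, these maps lie in $\mathcal V$, and $\Delta$ is negative for $a=-a_0$ and positive for $a=a_0$. The number $\kappa$ depends only on $b$, is larger than $1$, and increases strictly with $b$.

Replace the periodic functions $\tf_{a,b}-\mathrm{Id}$ by Fej\'er means of high order. We get a continuous two-parameter family of real-analytic diffeomorphisms in $\mathcal V$, with the same signs of $\Delta$ for $a=\pm a_0$. Moreover, there is a nondegenerate interval of numbers $\kappa_*>1$ such that $\kappa<\kappa_*$ on the side $b=b_0$ and $\kappa>\kappa_*$ on the side $b=2b_0$. By the Poincar\'e--Miranda theorem, for each such $\kappa_*$ the family contains a map with $\Delta=0$ and $\kappa=\kappa_*$.

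Theorem \ref{main} applies to these maps, and by (\ref{shape}) different values of $\kappa_*$ give different rotation sets. As there are only countably many integer affine maps, the corollary follows. $\Box$

\end{document}
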